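\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=410pt,totalheight=640pt]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On quasitraces of reduced twisted group C$^*$-algebras and crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}
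\maketitle

\begin{abstract}
We show that every quasitrace on the reduced twisted C$^*$-algebra of a discrete group is a trace. No exactness is assumed. For a non-amenable group, the same holds for all reduced twisted crossed products with unital coefficients. It follows that a countable group is C$^*$-simple if and only if its reduced C$^*$-algebra becomes selfless after tensoring with the Jiang--Su algebra, and that a reduced twisted group C$^*$-algebra with a unique tracial state and finite stable rank is simple.
\end{abstract}

\section{Introduction}

Throughout, groups are discrete, tensor products are minimal, and \emph{quasitrace} means normalized $2$-quasitrace on a unital C$^*$-algebra. Let $G$ be a group and $\sigma\in Z^2(G,\T)$. Following B\'edos and Omland \cite{BO1}, the pair $(G,\sigma)$ is called \emph{C$^*$-simple} if $C_r^*(G,\sigma)$ is simple, and it has the \emph{unique trace property} if $C^*_r(G,\sigma)$ has only one tracial state. The traces of these algebras are by now well understood \cite{BKKO,BrK}. However, stable finiteness, the order on $K_0$ and the comparison of positive elements are governed by quasitraces \cite{BH,BR}. Information about traces bears on these matters only once quasitraces are known to be linear.

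\medskip Kaplansky's quasitrace conjecture asserted that they always are. U.~Haagerup \cite{Haa} proved it for exact C$^*$-algebras, hence for $C_r^*(G,\sigma)$ when $G$ is exact. His theorem is the reason for the exactness hypothesis in \cite[Corollary~2.4]{BO1}, which says that the unique trace property and stable rank one together imply C$^*$-simplicity. Non-exact groups exist \cite{Osa}, and the conjecture has recently been refuted: there is a separable unital C$^*$-algebra that has a quasitrace but no tracial state \cite{OAI}. In particular, it fails for the full C$^*$-algebra of the free group $\F_\infty$. For reduced C$^*$-algebras of non-exact groups, the positive results we know of rest on additional structure in the group. The main examples are the groups whose reduced C$^*$-algebra is \emph{selfless} in the sense of L.~Robert \cite{Rob1}, such as acylindrically hyperbolic groups with trivial finite radical \cite{AGKP,Oz}.

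\medskip Our main result is that \emph{every quasitrace on $C_r^*(G,\sigma)$ is a trace, for every group $G$ and every $\sigma$} (cf.\ Corollary~\ref{all}). More is true. If $G$ is non-amenable, then every quasitrace on every reduced twisted crossed product of a unital C$^*$-algebra $B$ by $G$ is a trace, even when $B$ itself violates the conjecture (cf.\ Theorem~\ref{main}). If $G$ is amenable, then a quasitrace on the crossed product is a trace as soon as its restriction to $B$ is one (cf.\ Theorem~\ref{amenable}). Haagerup \cite{Haa} showed that $B\otimes C_r^*(\F_\infty)$ is properly infinite whenever $B$ has no tracial state. Up to passing to matrices, we find that the groups which can replace $\F_\infty$ here are exactly the non-amenable ones (cf.\ Example~\ref{ex}).

\medskip Our strategy goes back to the random matrix proof of Haagerup's theorem, due to Haagerup and S.~Thorbj{\o}rnsen \cite{HT}. Their estimates for the extreme singular values of a Gaussian matrix with operator coefficients require exactness. We obtain estimates with the same constants by using matrices over the group algebra, in which each group element carries a coefficient of rank one. Non-amenability splits such a matrix into a part with sparse output and a part with sparse input. On sparse vectors the relevant Gaussian matrices are almost isometric, whatever the coefficient algebra is. The last fact is the restricted isometry property of E.~Cand\`es and T.~Tao \cite{CT}. Splittings of this kind are familiar from work on Dixmier's unitarizability problem \cite{BF,GGMT}, and we claim no priority for the idea of pairing them with random vectors. The two parts act much like creation and annihilation operators, as in N.~Ozawa's treatment of selflessness \cite{Oz}.

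\medskip In the last section we return to C$^*$-simplicity. A central open problem asks whether $C_r^*(G)$ is selfless for every nontrivial C$^*$-simple group \cite[Problem~XCI]{STW}; see \cite{AGKP,Oz,Vig} for large classes of groups where this holds. Using a theorem of Robert \cite{Rob2}, we show that the answer is positive for all countable groups and all twists after tensoring with the Jiang--Su algebra $\JS$ (cf.\ Corollary~\ref{untwisted}). The problem without $\JS$ is not settled here. We also remove exactness from \cite[Corollary~2.4]{BO1}.

\section{Preliminaries}

\subsection{On twisted crossed products}

Let $(\alpha,\omega)$ be a twisted action of a group $G$ on a unital C$^*$-algebra $B$, and let $A=C_r^*(B,G,\alpha,\omega)$ be the reduced twisted crossed product \cite{Bed}. It is generated by $B$ and unitaries $u_g$, $g\in G$, with $u_e=1$ and
\[
u_gbu_g^*=\alpha_g(b)\,,\qquad u_gu_h=\omega(g,h)\,u_{gh}\,.
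\]
For a finite set $T\subset G$ we put $A_T=\sum_{s\in T}Bu_s$. The union of these spaces is dense in $A$. The canonical conditional expectation $\E\colon A\to B$ vanishes on $Bu_s$ for $s\neq e$. When $\alpha$ is trivial and $\omega=\sigma\in Z^2(G,\T)$, we have $A=B\otimes C_r^*(G,\sigma)$.

We let $A$ act on $\Hi=\ell^2(G,H)$ by the regular representation induced from a faithful representation of $B$ on $H$. Elements of $B$ act pointwise, and $u_g$ moves the fibre over $y\in G$ to the fibre over $gy$. Consequently,
\begin{equation}\label{support}
\text{if $x\in A_T$ and $\xi\in\Hi$ is supported in $E\subset G$, then $x\xi$ is supported in $TE$.}
\end{equation}
The projection of $\Hi$ onto $\ell^2(E,H)$ is denoted by $P_E$. An element of $A$ acts diagonally on each $\Hi^n$, and a scalar $m\times n$ matrix is regarded as an operator from $\Hi^n$ to $\Hi^m$. These two kinds of operators commute.

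\subsection{On quasitraces}

In this subsection $A$ is any unital C$^*$-algebra. A \emph{quasitrace} on $A$ is a map $\theta\colon A\to\C$ with $\theta(1)=1$ such that
\begin{itemize}\itemsep0pt
\item[(i)] $\theta(x^*x)=\theta(xx^*)\geq 0$ for all $x\in A$;
\item[(ii)] $\theta$ is linear on every commutative C$^*$-subalgebra;
\item[(iii)] $\theta(a+ib)=\theta(a)+i\theta(b)$ for self-adjoint $a,b$;
\item[(iv)] $\theta$ extends from the upper left corner to a map on $M_2(A)$ satisfying (i)--(iii).
\end{itemize}
We need the following standard facts; see \cite{BH}, \cite[Remark~2.27]{BlK} and \cite{MR}. A quasitrace extends uniquely to a compatible family of maps on the algebras $M_n(A)$ satisfying (i)--(iii). These are again denoted by $\theta$, so that $\theta(1_n)=n$. For $a\in M_n(A)_+$, let $\mu_a$ be the measure on the spectrum of $a$ that represents $\theta$ on $C^*(a,1_n)$, and set
\[
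d_\theta(a)=\mu_a\big((0,\infty)\big)\,.
\]
Write $a\precsim b$ if $z_l^*bz_l\to a$ for some sequence of matrices $z_l$ over $A$. Then $d_\theta$ is additive on direct sums, and $a\precsim b$ implies $d_\theta(a)\le d_\theta(b)$. In particular, $d_\theta(a+b)\le d_\theta(a)+d_\theta(b)$. Finally,
\begin{equation}\label{exist}
\text{$A$ has a quasitrace}\iff\text{no $M_n(A)$ is properly infinite.}
\end{equation}

Our criterion for linearity involves only partitions of the unit.

\begin{lemma}\label{criterion}
Let $\theta$ be a quasitrace on $A$. Assume that
\begin{equation}\label{hall}
\sum_{j=1}^m d_\theta(b_j)\geq \frac qp
\end{equation}
whenever $p,q\in\N$ and $b_1,\dots,b_m\in A_+$ satisfy $\sum_j b_j=1$ and $\max_j\|b_j\|<p/q$. Then $\theta$ is a tracial state.
\end{lemma}

\begin{proof}
Let $a_1,a_2,a_3\in A_+$ have sum $1$, and let $N\geq2$. For $\nu=1,\dots,N$ and $t\in[0,1]$, set
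\[
f_\nu(t)=\min\Big\{\Big(t-\frac{\nu-1}N\Big)_+,\ \frac1N\Big\}\,.
\]
Then $\sum_\nu f_\nu(t)=t$, and at most $Nt+1$ of the numbers $f_\nu(t)$ are nonzero. The $3N$ elements $f_\nu(a_i)$ have sum $1$ and norm less than $1/(N-1)$. Hence \eqref{hall} gives
\[
N-1\le\sum_{i,\nu}d_\theta\big(f_\nu(a_i)\big)\le\sum_i\int(Nt+1)\,d\mu_{a_i}(t)=N\sum_i\theta(a_i)+3\,.
\]
Letting $N\to\infty$, we get $\theta(a_1)+\theta(a_2)+\theta(a_3)\geq1$. As $\theta(a_3)=1-\theta(a_1+a_2)$, this says that $\theta(a_1+a_2)\le\theta(a_1)+\theta(a_2)$. By scaling, $\theta$ is subadditive on $A_+$.

For positive contractions $a$ and $b$, subadditivity applied to $1-a$ and $1-b$ gives the opposite inequality $\theta(a+b)\geq\theta(a)+\theta(b)$. Thus $\theta$ is additive on $A_+$. Adding multiples of the unit, we see that it is additive on self-adjoint elements, hence linear. It is tracial by (i).
\end{proof}

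\subsection{On non-amenable groups and Gaussian matrices}

The first lemma is the only place where non-amenability is used. It is a version of the splittings considered in \cite{BF,GGMT}.

\begin{lemma}\label{split}
Let $G$ be non-amenable and $\delta>0$. There are arbitrarily large $n\in\N$ for which one can find $g_1,\dots,g_n\in G$ and subsets $E_1,\dots,E_n\subset G$ such that, for every $y\in G$,
\[
\big|\{i\mid y\in g_iE_i\}\big|\le\delta n\qquad\text{and}\qquad\big|\{i\mid y\notin E_i\}\big|\le\delta n\,.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the left regular representation. By Kesten's criterion \cite{Kes}, there is a finite set $S\subset G$ with $\rho:=\big\||S|^{-1}\sum_{s\in S}\lambda(s)\big\|<1$. Necessarily $|S|\geq2$. Put $n=|S|^l$, and list the products of $l$ elements of $S$, with repetitions, as $g_1,\dots,g_n$. Then $\|\sum_i\lambda(g_i)\|\le\rho^ln$. For all large $l$, the integer $r=\lceil\rho^ln\rceil$ is at most $\delta n$.

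Consider the bipartite multigraph whose vertex set consists of two copies $G_0$ and $G_1$ of $G$, and which has an edge $(i,y)$ from $y\in G_0$ to $g_iy\in G_1$ for all $i$ and $y$. If a finite set $\mathcal F$ of edges has endpoint sets $K_0\subset G_0$ and $K_1\subset G_1$, then
\[
|\mathcal F|\le\Big\langle\sum_i\lambda(g_i)1_{K_0},1_{K_1}\Big\rangle\le r\sqrt{|K_0|\,|K_1|}\le r\,(|K_0|+|K_1|)\,.
\]
Give each vertex $r$ slots. The inequality is Hall's condition for assigning distinct slots to the edges, each edge receiving a slot at one of its endpoints. Every edge has only finitely many options, so such an assignment exists \cite{Hall}. Let $E_i$ be the set of $y$ for which $(i,y)$ receives a slot in $G_1$. The two numbers in the statement count the occupied slots at $y\in G_1$ and at $y\in G_0$, respectively.
\end{proof}

A linear map $R$ is called an \emph{$\eps$-isometry} if $(1-\eps)\|z\|\le\|Rz\|\le(1+\eps)\|z\|$ for all $z$. For a real matrix this is a condition on the singular values, so it persists when $z$ has entries in a complex Hilbert space.

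Let $\Gamma$ be an $N\times M$ matrix with independent standard real Gaussian entries, where $M\le N$. By \cite[Theorem~II.13]{DS}, its singular values all lie within $\sqrt M+t$ of $\sqrt N$, except with probability at most $2e^{-t^2/2}$. Taking $t=\eps\sqrt N/2$, we obtain
\begin{equation}\label{gauss}
\mathbb P\big(N^{-1/2}\,\Gamma\text{ is not an $\eps$-isometry}\big)\le2e^{-\eps^2N/8}\qquad\text{if }M\le\eps^2N/4\,.
\end{equation}
The next lemma follows by the usual union bound, as in \cite{CT}.

\begin{lemma}\label{frames}
Let $m,p,q\in\N$ and $0<\eps<1$. There is $\beta>0$ such that the following holds for all large $n$. One can find $k\in\N$, a real $qk\times n$ matrix $W$ and real $pk\times n$ matrices $V_1,\dots,V_m$ such that
\begin{itemize}\itemsep2pt
\item[a)] $c:=\sqrt{qk/n}\le\eps$, and $cW^*$ is an $\eps$-isometry;
\item[b)] the $mpk\times n$ matrix $V$ obtained by stacking $V_1,\dots,V_m$ has norm at most $(1+\eps)\sqrt{n/(pk)}$;
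\item[c)] for every $I\subset\{1,\dots,n\}$ with $|I|\le\beta n$, the restrictions of $W,V_1,\dots,V_m$ to $\C^I$ are $\eps$-isometries.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\kappa=\eps^2/(4(mp+q))$ and choose $\beta\in(0,1)$ with $\beta\log(e/\beta)<\eps^2\kappa/16$. Let $k=\lfloor\kappa n\rfloor$, with $n$ so large that $k\geq\kappa n/2$. Choose all entries to be independent centred Gaussians, of variance $1/(qk)$ for $W$ and $1/(pk)$ for the $V_j$.

Both $qk$ and $mpk$ are at most $\eps^2n/4$. Applying \eqref{gauss} to $\sqrt{qk}\,W^*$ and $\sqrt{pk}\,V^*$, we see that a) and b) hold except with probability at most $4e^{-\eps^2n/8}$.

For c), it suffices to treat sets of size $s=\lfloor\beta n\rfloor$. We have $s\le\eps^2k/4$, and there are at most $(e/\beta)^{\beta n}$ such sets. By \eqref{gauss}, c) fails with probability at most
\[
2(m+1)\,(e/\beta)^{\beta n}\,e^{-\eps^2\kappa n/16}\,.
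\]
Both probabilities tend to $0$ as $n\to\infty$.
\end{proof}

\section{On crossed products by non-amenable groups}

The goal of this section is the following theorem.

\begin{theorem}\label{main}
Let $A=C_r^*(B,G,\alpha,\omega)$, where $G$ is non-amenable and $B$ is any unital C$^*$-algebra.
\begin{itemize}
\item[a)] Let $p,q\in\N$, and let $b_1,\dots,b_m\in A_+$ satisfy $\sum_jb_j=1$ and $\max_j\|b_j\|<p/q$. Then there is $k\in\N$ such that
\[
1_{qk}\precsim(b_1\oplus\dots\oplus b_m)\otimes1_{pk}\,.
\]
\item[b)] Every quasitrace on $A$ is a tracial state.
\end{itemize}
\end{theorem}

The estimate below takes the place of the singular value bounds of \cite{HT}. It is important that the bounds do not depend on $T$, although $k$ does.

\begin{proposition}\label{estimate}
Let $G$ be non-amenable, let $T\subset G$ be a finite set containing $e$, and let $m,p,q\in\N$ and $0<\eps<1/4$. There exist $k\in\N$ and $pk\times qk$ matrices $Y_1,\dots,Y_m$ with the following properties.

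Their entries are linear combinations of the $u_g$, and neither $k$ nor the coefficients depend on $(B,\alpha,\omega)$. Moreover, if $x_1,\dots,x_m\in A_T$ and $s_0,s_1,M\geq0$ satisfy
\[
s_0^2\le\sum_jx_j^*x_j\le s_1^2\qquad\text{and}\qquad\max_j\|x_j\|\le M\,,
\]
then for every unit vector $\xi\in\Hi^{qk}$ we have
\[
(1-4\eps)s_0-(1+\eps)^2M\sqrt{q/p}\ \le\ \Big(\sum_j\|x_jY_j\xi\|^2\Big)^{1/2}\le\ (1+\eps)^2\big(s_1+M\sqrt{q/p}\,\big)\,.
\]
\end{proposition}

\begin{proof}
Let $\beta$ be as in Lemma~\ref{frames}. Apply Lemma~\ref{split} with $\delta=\beta/|T|$ to get $g_1,\dots,g_n$ and $E_1,\dots,E_n$, where $n$ is large enough for Lemma~\ref{frames} to provide $k$, $c$, $W$ and $V_1,\dots,V_m$. Define
\[
U=\diag(u_{g_1},\dots,u_{g_n})\,,\qquad J=cW^*\,,\qquad Y_j=V_j\,U\,J\,.
\]
We will also use the projections $P=\diag(P_{E_1},\dots,P_{E_n})$ and $Q=1-P$ on $\Hi^n$. They need not belong to $M_n(A)$, and they serve only to estimate norms.

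Call $\zeta=(\zeta_1,\dots,\zeta_n)\in\Hi^n$ \emph{sparse} if, for each $y\in G$, at most $\beta n$ of the vectors $\zeta_i(y)\in H$ are nonzero. Applying Lemma~\ref{frames}~c) at each $y$ and summing over $y$, we get
\begin{equation}\label{rip}
(1-\eps)\|\zeta\|\le\|R\zeta\|\le(1+\eps)\|\zeta\|\qquad\text{for $\zeta$ sparse and }R\in\{W,V_1,\dots,V_m\}\,.
\end{equation}

Fix a unit vector $\xi\in\Hi^{qk}$, and set $\zeta=UPJ\xi$ and $\eta=UQJ\xi$. Then
\begin{equation}\label{decomp}
x_jY_j\xi=x_jV_j\zeta+x_jV_j\eta\,.
\end{equation}

We first treat $\eta$. The $i$th coordinate of a vector in the range of $Q$ is supported in $G\setminus E_i$. Such a vector is sparse by Lemma~\ref{split}, so \eqref{rip} gives $\|WQ\|\le1+\eps$. Taking adjoints, we find that $\|QJ\|\le(1+\eps)c$, and hence $\|\eta\|\le(1+\eps)c$. Together with Lemma~\ref{frames}~b), this yields
\begin{equation}\label{small}
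\Big(\sum_j\|x_jV_j\eta\|^2\Big)^{1/2}\le M\,\|V\|\,\|\eta\|\le(1+\eps)^2M\sqrt{\frac n{pk}}\sqrt{\frac{qk}n}=(1+\eps)^2M\sqrt{q/p}\,.
\end{equation}

We now turn to $\zeta$. Since $J$ is an $\eps$-isometry and $\|\eta\|\le2\eps$, we have
\[
1-3\eps\le\|\zeta\|\le1+\eps\,.
\]
The $i$th coordinate of $\zeta$ is supported in $g_iE_i$. By \eqref{support}, the $i$th coordinate of $x_j\zeta$ is therefore supported in $Tg_iE_i$. A point $y$ lies in $Tg_iE_i$ only if $t^{-1}y\in g_iE_i$ for some $t\in T$, and this happens for at most $|T|\delta n=\beta n$ indices $i$. Thus each $x_j\zeta$ is sparse. As $x_jV_j\zeta=V_jx_j\zeta$, we get from \eqref{rip} that
\[
(1-\eps)^2\sum_j\|x_j\zeta\|^2\le\sum_j\|x_jV_j\zeta\|^2\le(1+\eps)^2\sum_j\|x_j\zeta\|^2\,.
\]
The sum $\sum_j\|x_j\zeta\|^2$ lies between $s_0^2\|\zeta\|^2$ and $s_1^2\|\zeta\|^2$. Hence
\begin{equation}\label{large}
(1-4\eps)s_0\le\Big(\sum_j\|x_jV_j\zeta\|^2\Big)^{1/2}\le(1+\eps)^2s_1\,.
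\end{equation}
The assertion follows from \eqref{decomp}, \eqref{small}, \eqref{large} and the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
$a)$ Choose $M>0$ with $\max_j\|b_j\|<M^2<p/q$, and then $\eps\in(0,1/4)$ so small that
\[
\gamma:=(1-4\eps)(1-\eps)-(1+\eps)^2M\sqrt{q/p}>0\,.
\]
Put $C=(1+\eps)^2(\sqrt m+\sqrt{q/p}\,)$. Approximating the elements $b_j^{1/2}$, we find a finite set $T\ni e$ and $x_1,\dots,x_m\in A_T$ such that
\[
\|x_j\|\le M\,,\qquad\sum_jx_j^*x_j\geq(1-\eps)^2\,,\qquad\|x_j^*x_j-b_j\|\le\frac{\gamma^2}{2C^2}\,.
\]
Let $k$ and $Y_1,\dots,Y_m$ be given by Proposition~\ref{estimate}. Its lower bound shows that $\sum_jY_j^*x_j^*x_jY_j\geq\gamma^2$. Its upper bound, applied to the tuple $(1,\dots,1)$, shows that $\sum_jY_j^*Y_j\le C^2$. Therefore
\[
\sum_jY_j^*b_jY_j\geq\gamma^2-\frac{\gamma^2}{2C^2}\,C^2=\frac{\gamma^2}2\qquad\text{in }M_{qk}(A)\,.
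\]
The left-hand side equals $Y^*\big(\bigoplus_jb_j\otimes1_{pk}\big)Y$, where $Y$ is obtained by stacking the $Y_j$. Since it is invertible, $1_{qk}\precsim\bigoplus_jb_j\otimes1_{pk}$.

\medskip $b)$ Let $\theta$ be a quasitrace on $A$. Applying $d_\theta$ to the relation in a), we get $qk\le pk\sum_jd_\theta(b_j)$. This is \eqref{hall}, so Lemma~\ref{criterion} applies.
\end{proof}

\section{On crossed products by amenable groups}

For amenable $G$, a hypothesis on $B$ is needed, since $B\otimes C_r^*(G)$ has $B$ as a quotient. The obvious necessary condition is also sufficient.

\begin{theorem}\label{amenable}
Let $A=C_r^*(B,G,\alpha,\omega)$, where $G$ is amenable and $B$ is unital. If $\theta$ is a quasitrace on $A$ whose restriction to $B$ is linear, then $\theta$ is a tracial state.
\end{theorem}

\begin{proof}
Let $b_1,\dots,b_m$ and $p,q$ be as in Lemma~\ref{criterion}. We verify \eqref{hall}.

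Apply Proposition~\ref{estimate} to the free group $\F_2$, with $T=\{e\}$, $M=\max_j\|b_j\|^{1/2}$ and $\eps$ so small that $\gamma:=1-4\eps-(1+\eps)^2M\sqrt{q/p}>0$. We obtain $k$ and $pk\times qk$ matrices $Y_j$ over the group algebra $\C\F_2$. Set $Z_j=Y_j^*Y_j$. For the trivial action on any unital C$^*$-algebra $D$, the proposition with $x_j=c_j^{1/2}$ says that
\begin{equation}\label{free}
\sum_jc_j\otimes\lambda(Z_j)\geq\gamma^2\qquad\text{whenever }c_j\in D_+,\ \ \sum_jc_j=1,\ \ \|c_j\|\le M^2\,.
\end{equation}
Fix $C>0$ such that $\sum_j\|\pi(Z_j)\|\le C$ for every unitary representation $\pi$ of $\F_2$.

For a nonempty finite set $F\subset G$, define a unital completely positive map
\[
\varphi\colon A\to M_F(B)\,,\qquad\varphi(x)=\big[\E(u_g^*xu_h)\big]_{g,h\in F}\,.
\]
Let $w$ be the column with entries $|F|^{-1/2}u_g^*$, $g\in F$. Then $w^*w=1$, and
\[
w^*\varphi(x)w=\frac{|F\cap sF|}{|F|}\,x\qquad\text{for }x\in Bu_s\,.
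\]
By F{\o}lner's condition, we can choose $F$ so that the elements $c_j=\varphi(b_j)$ satisfy
\begin{equation}\label{folner}
\|w^*c_jw-b_j\|\le\frac{\gamma^2}{4C}\qquad\text{for all }j\,.
\end{equation}
Note that \eqref{free} applies to these $c_j$, with $D=M_F(B)$.

Choose a decreasing sequence of finite index normal subgroups of $\F_2$ with trivial intersection. Let $\pi_l$ be the regular representation of the $l$th quotient, let $n_l$ be its dimension, and put
\[
z_l=\sum_jc_j\otimes\pi_l(Z_j)\in M_{|F|qkn_l}(B)_+\,.
\]
By uniqueness of extensions, $\theta$ agrees on matrices over $B$ with the trace induced by $\theta|_B$. The normalized characters of the $\pi_l$ converge pointwise to the canonical trace of $\F_2$. Hence the normalized moments of $z_l$ converge to those of $\sum_jc_j\otimes\lambda(Z_j)$ with respect to the product trace. As $\|z_l\|\le C$, the normalized spectral measures converge weakly, and by \eqref{free} the limit is supported in $[\gamma^2,\infty)$. It follows that $h_l=(\gamma^2/2-z_l)_+$ satisfies
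\[
d_\theta(h_l)/n_l\to0\,.
\]

We have $z_l+h_l\geq\gamma^2/2$. Compressing by the isometry $w_l=w\otimes1_{qkn_l}$ and using \eqref{folner}, we get
\[
\sum_jb_j\otimes\pi_l(Y_j)^*\pi_l(Y_j)+w_l^*h_lw_l\geq\gamma^2/4\qquad\text{in }M_{qkn_l}(A)\,.
\]
Here $b_j\otimes\pi_l(Y_j)^*\pi_l(Y_j)\precsim b_j\otimes1_{pkn_l}$ and $w_l^*h_lw_l\precsim h_l$. Thus
\[
qkn_l\le pkn_l\sum_jd_\theta(b_j)+d_\theta(h_l)\,.
\]
Dividing by $pkn_l$ and letting $l\to\infty$ gives \eqref{hall}.
\end{proof}

Theorems~\ref{main} and~\ref{amenable} together cover all groups.

\begin{corollary}\label{all}
Let $G$ be any group. If all quasitraces on a unital C$^*$-algebra $B$ are traces, then the same holds for every reduced twisted crossed product of $B$ by $G$. In particular, for every $\sigma\in Z^2(G,\T)$, every quasitrace on $C_r^*(G,\sigma)$ is a trace.
\end{corollary}

By Haagerup's theorem \cite{Haa}, the hypothesis on $B$ is satisfied when $B$ is exact. The last assertion of the corollary does not use his theorem.

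\section{On \texorpdfstring{C$^*$}{C*}-simplicity and the unique trace property}

Let $A\neq\C$ be a unital C$^*$-algebra with a faithful tracial state $\tau$. It is \emph{selfless} \cite{Rob1} if the diagonal embedding of $A$ into some norm ultrapower of $A$ extends to a trace-preserving embedding of the reduced free product $(A,\tau)*(A,\tau)$. It has \emph{strict comparison with respect to $\tau$} if $a\precsim b$ for all positive matrices $a,b$ over $A$ with $d_\tau(a)<d_\tau(b)$. We will use the following results.
\begin{itemize}
\item[(R1)] If $A$ is selfless, then it is simple and has stable rank one \cite[Theorem~3.1]{Rob1}.
\item[(R2)] If $A$ is simple and infinite-dimensional, $\tau$ is its only tracial state, and $A$ has strict comparison with respect to $\tau$, then $A$ is selfless \cite[Theorem~1.1]{Rob2}.
\item[(R3)] The Cuntz semigroup of a $\JS$-stable C$^*$-algebra is almost unperforated. If $A$ is simple, its Cuntz semigroup is almost unperforated, and $\tau$ is its only quasitrace, then $A$ has strict comparison with respect to $\tau$; see \cite[Sections~3 and~4]{Ror}.
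\item[(R4)] Finite stable rank passes to quotients and matrix algebras, and a properly infinite unital C$^*$-algebra has infinite stable rank \cite{Rie}.
\end{itemize}
Recall also that $A$ has the \emph{QTS property} of G.~Murphy \cite{Mur} if each of its nonzero quotients has a tracial state.

\begin{theorem}\label{simple}
Let $G$ be countable, assume that $(G,\sigma)$ has the unique trace property, and put $A=C_r^*(G,\sigma)$. The following are equivalent:
\begin{itemize}\itemsep0pt
\item[(i)] $(G,\sigma)$ is C$^*$-simple;
\item[(ii)] $A\otimes\JS$ is selfless;
\item[(iii)] $A\otimes\JS$ has stable rank one;
\item[(iv)] no matrix algebra over a nonzero quotient of $A$ is properly infinite;
\item[(v)] $A$ has the QTS property.
\end{itemize}
If these conditions hold, $G$ is infinite and the Cuntz semigroup of $A$ is almost unperforated, then $A$ itself is selfless.
\end{theorem}

\begin{proof}
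$(i)\Rightarrow(ii)$: The algebra $A\otimes\JS$ is simple and infinite-dimensional, and it has a unique tracial state because both factors do. It is a reduced twisted crossed product of the nuclear algebra $\JS$ by $G$. By Corollary~\ref{all}, its tracial state is its only quasitrace. Now apply (R3) and (R2). The same argument, applied to $A$, proves the last assertion of the theorem.

$(ii)\Rightarrow(iii)$: This is part of (R1).

$(iii)\Rightarrow(iv)$: If $M_n(A/I)$ is properly infinite, then so is $M_n(A/I)\otimes\JS$. The latter is a quotient of $M_n(A\otimes\JS)$, which contradicts (R4).

$(iv)\Rightarrow(v)$: A nonzero quotient of $A$ has a quasitrace by \eqref{exist}. Its pullback to $A$ is linear by Corollary~\ref{all}, so it is a tracial state on the quotient.

$(v)\Rightarrow(i)$: This is Murphy's argument. A tracial state on a quotient $A/I$ pulls back to the canonical trace of $A$, which is faithful. Hence $I=\{0\}$.
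\end{proof}

The last two implications do not use countability. Combining them with (R4), we obtain the following strengthening of \cite[Corollary~2.4]{BO1} and of the corresponding part of \cite[Theorem~2.1]{BO2}.

\begin{corollary}
Let $G$ be any group. If $(G,\sigma)$ has the unique trace property and $C_r^*(G,\sigma)$ has finite stable rank, then $(G,\sigma)$ is C$^*$-simple.
\end{corollary}

\begin{corollary}\label{untwisted}
Let $G$ be a group.
\begin{itemize}
\item[a)] $C_r^*(G)$ has a unique quasitrace if and only if the amenable radical of $G$ is trivial. In that case, for every $\sigma\in Z^2(G,\T)$, the algebra $C_r^*(G,\sigma)$ has a unique quasitrace and its ordered $K_0$-group has a unique state.
\item[b)] If $G$ is countable, then $G$ is C$^*$-simple if and only if $C_r^*(G)\otimes\JS$ is selfless. In that case, $C_r^*(G,\sigma)\otimes\JS$ is selfless for every $\sigma\in Z^2(G,\T)$.
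\end{itemize}
\end{corollary}

\begin{proof}
By \cite{BKKO}, $G$ has the unique trace property exactly when its amenable radical is trivial, and every C$^*$-simple group has this property. By \cite{BrK}, both the unique trace property and C$^*$-simplicity pass from $G$ to every pair $(G,\sigma)$. Every state on the $K_0$-group of a unital C$^*$-algebra comes from a quasitrace \cite{BR}. So a) follows from Corollary~\ref{all}, and b) follows from Theorem~\ref{simple} and (R1).
\end{proof}

For crossed products we get an analogue of Tarski's alternative.

\begin{corollary}\label{tarski}
Let $A=C_r^*(B,G,\alpha,\omega)$, where $G$ is non-amenable and $B$ is unital. Then exactly one of the following holds: $B$ has an $\alpha$-invariant tracial state, or $M_n(A)$ is properly infinite for some $n$.
\end{corollary}

\begin{proof}
If $\tau$ is an invariant tracial state on $B$, then $\tau\circ\E$ is a tracial state on $A$, so no $M_n(A)$ is properly infinite. Conversely, if no $M_n(A)$ is properly infinite, then $A$ has a quasitrace by \eqref{exist}. It is a trace by Theorem~\ref{main}, and its restriction to $B$ is invariant.
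\end{proof}

\begin{example}\label{ex}
Let $D$ be the separable unital C$^*$-algebra of \cite{OAI}, which has a quasitrace but no tracial state. If $G$ is amenable, then $D\otimes C_r^*(G)$ maps onto $D$ and so has a quasitrace. If $G$ is non-amenable, then Corollary~\ref{tarski} applies to the trivial action on $D$. Hence
\[
\text{$G$ is non-amenable}\iff M_n\big(D\otimes C_r^*(G)\big)\text{ is properly infinite for some }n\,.
\]
The algebra $D$ also shows that two of our hypotheses are needed. It is a quotient of $C^*(\F_\infty)$, so Corollary~\ref{all} fails for full group C$^*$-algebras. Moreover, for every group $G$, the crossed product of $c_0(G,D)$ by translation is $D\otimes\mathcal K(\ell^2(G))$. So Theorem~\ref{main}~b) does not extend to non-unital coefficients and unbounded quasitraces.
\end{example}

The integer $k$ in Theorem~\ref{main} depends on the supports of the elements that approximate the $b_j^{1/2}$, and we have no bound for it that is uniform in these supports. This is why $\JS$ appears in our results. By Theorem~\ref{simple}, a positive answer to the following question would give a positive answer to \cite[Problem~XCI]{STW} for countable groups. It would also show that these groups have reduced C$^*$-algebras of stable rank one, as asked in \cite[Question~2.2]{BO2}.

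\begin{question}
Is the Cuntz semigroup of $C_r^*(G)$ almost unperforated for every C$^*$-simple group $G$?
\end{question}

\end{document}
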